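\documentclass{article}
\usepackage{amsmath,amssymb,enumerate}

\def\A{{\mathbb A}}
\def\B{{\mathbb B}}
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\Q{{\mathbb Q}}
\def\CF{{\cal F}}
\def\CO{{\cal O}}
\def\CS{{\cal S}}
\def\fa{{\mathfrak a}}
\def\fB{{\mathfrak B}}
\def\fc{{\mathfrak c}}
\def\fd{{\mathfrak d}}
\def\h{{\mathfrak h}}
\def\m{{\mathfrak m}}
\def\n{{\mathfrak n}}
\def\p{{\mathfrak p}}
\def\ft{{\mathfrak t}}
\def\Ga{\Gamma}
\def\ga{\gamma}
\def\La{\Lambda}
\def\ph{\varphi}
\def\bs{\backslash}
\def\fin{{\rm fin}}
\def\cl{\operatorname{cl}}
\def\gr{\operatorname{gr}}
\def\Gr{\operatorname{Gr}}
\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}
\def\SU{\operatorname{SU}}
\def\U{\operatorname{U}}
\def\Hom{\operatorname{Hom}}
\def\tr{\operatorname{tr}}
\def\vol{\operatorname{vol}}
\def\prf{\noindent{\bf Proof: }}
\def\qed{\hfill$\square$\par\medskip}
\newcommand{\ip}[1]{\langle #1\rangle}
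\newcommand{\ol}[1]{\overline{#1}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Higher order automorphic forms and nilpotent quotients of complex hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:}
The higher order automorphic forms of a lattice are governed by its Malcev Lie algebra.
For a cocompact congruence lattice of simple type and level $N$ in $\SU(n,1)$, this Lie algebra is shown to be finite dimensional, of class $O(N^4)$, once $n$ exceeds a power of $N$.
For every $n\ge 21$, each cocompact commensurability class of simple type contains a congruence tower, with trivial intersection and unbounded first Betti number, along which the class is at most two.
In general the class has no bound independent of the level.
The proofs turn higher order forms into cycles in Tits buildings.

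\section*{Introduction}

An automorphic form of order $q$ for a group $\Ga$ is annihilated by the $q$-th power of the augmentation ideal of $\C[\Ga]$.
Deitmar \cite{Dei} studies these forms through the order-lowering map
$$
\Gr M_{k,q}(\Ga)\ \hookrightarrow\ H^1(\Ga,\C)^{\otimes(q-1)}\otimes M_k(\Ga),
$$
so that their structure theory becomes the problem of finding its image.
For Fuchsian groups the dimensions are known \cite{DS}, and in genus at least two they grow exponentially with $q$.
Beyond the upper half plane, the only irreducible bounded symmetric domains whose lattices can have $H^1(\Ga,\C)\ne0$ are the complex balls.
There the image is determined by the Malcev Lie algebra of $\Ga$, that is, by its torsion-free nilpotent quotients.

Kazhdan \cite{Kaz} used theta series to show that lattices of simple type in $\SU(n,1)$ have congruence subgroups with $H^1\neq 0$.
By Bergeron, Millson and Moeglin \cite{BMM}, see also Liu \cite{Liu}, theta series give all of $H^1$.
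Clozel \cite{Clo} and Venkataramana \cite{Ve} proved that cup products are non-zero after suitable Hecke translations.
Stover and Toledo \cite{ST} used cup products to construct two-step nilpotent quotients of central extensions of these lattices.
These results do not decide whether the Malcev Lie algebra of a given lattice is finite dimensional.

In this paper we show that in high dimension it is.
Let $\cl(\Ga)$ be the supremum of the classes of the torsion-free nilpotent quotients of $\Ga$.
Fix a CM field, and let $\Ga_n(N)\subset\SU(n,1)$ be the cocompact lattice of simple type and level $N$ defined in Section \ref{arith}.
Our main result, Theorem \ref{A}, is that
$$
\cl(\Ga_n(N))\ \le\ CN^4\qquad\text{for all }n\ge N^A,
$$
where $A$ and $C$ depend only on the field.
It follows that the dimensions of the spaces of higher order forms grow polynomially with the order.
It also follows that all deformations of the trivial representation, in any rank, have nilpotent image.

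The phenomenon persists when the dimension is fixed and the level grows at one non-split prime.
For every $n\ge 21$, Theorem \ref{B} gives a tower $\Ga(\p^k)$ in each commensurability class with
$$
\cl(\Ga(\p^k))\le 2\quad\text{for all }k,\qquad b_1(\Ga(\p^k))\to\infty.
$$
As a complement we show in Theorem \ref{C} that the bound in the first result has to grow with $N$.
So the Malcev Lie algebra of a compact ball quotient can be finite dimensional of arbitrarily large class.
This may be compared with the question whether nilpotent K\"ahler groups are virtually two-step nilpotent, for which see \cite{Cam,CT,Ro} and, in the open case, \cite{PR}.
Our lattices are not nilpotent, so we do not answer that question.
We also leave open the case of fixed dimension and arbitrary level.

The first section contains the statements and their consequences.
In the second we attach coefficients to cohomology classes, indexed by hermitian lines, and express the cup product through them.
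The tools are the Siegel--Weil formula \cite{We} and the inner product method of Rallis \cite{Ra}, which Li \cite{Li} applied to cohomology.
In the third section a higher order form becomes a function on the orthogonal frames of a hermitian space.
If the space is definite, this function is a cycle in its Tits building.
For a cycle that comes from a Lie bracket, any non-zero vector has only non-zero components in some frame of the support.
The level bounds these components from below, and a short vector then bounds the order.
Iterated integrals have been related to the Steinberg module in the setting of polylogarithms \cite{CRR}, and to theta series of higher rank in \cite{BKMN}.
The only input that depends on the endoscopic classification is the theorem of \cite{BMM} quoted as Theorem \ref{span}.

\section{Higher order invariants}
\subsection{Generalities}\label{gen}
Let $\Ga$ be a finitely generated group with lower central series $C^1\Ga\supset C^2\Ga\supset\cdots$.
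Homology and cohomology have complex coefficients.
The graded Lie algebra
$$
\gr(\Ga)=\bigoplus_{q\ge1}(C^q\Ga/C^{q+1}\Ga)\otimes\C
$$
is generated in degree one, and $\cl(\Ga)$ is the supremum of the degrees in which it is non-zero.
The Malcev Lie algebra is finite dimensional if and only if $\cl(\Ga)<\infty$.

The \emph{holonomy Lie algebra} $\h=\h(\Ga)=\bigoplus_q\h_q$ is the free Lie algebra on $H_1(\Ga)$, divided by the ideal generated by the image of the dual $H_2(\Ga)\to\bigwedge^2H_1(\Ga)$ of the cup product.
There is a natural surjection $\h(\Ga)\to\gr(\Ga)$.
It is an isomorphism if $\Ga$ is the fundamental group of a compact K\"ahler manifold \cite{DGMS}.

Let $R_q(\Ga)\subset H^1(\Ga)^{\otimes q}$ be the space of tensors killed by the cup product in each pair of adjacent slots.
It is the dual of the degree $q$ part of the enveloping algebra $U(\h)$.
The dual of $\h_2$ is the antisymmetric part of $R_2(\Ga)$.
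More generally, for $q\ge2$ a linear form $\lambda$ on $\h_q$ defines a tensor
\begin{equation}\label{dynkin}
w(a_1,\dots,a_q)=\lambda([a_1,[a_2,\dots[a_{q-1},a_q]\dots]]),\qquad a_i\in H_1(\Ga).
\end{equation}
By the Jacobi identity $w$ lies in $R_q(\Ga)$.
It is antisymmetric in its last two slots.

\subsection{Arithmetic groups}\label{arith}
Let $F$ be a totally real field of degree $d\ge2$, let $E/F$ be a CM extension, and let $\sigma_0$ be a real place of $F$.
Choose $a_0\in\CO_F$ negative at $\sigma_0$ and positive at the other real places.
Put $m=n+1$, and let $V=V_n$ be $E^m$ with the hermitian form
$$
a_0|y_0|^2+|y_1|^2+\dots+|y_n|^2.
$$
Let $G=\SU(V)$.
The congruence subgroups of $G(F)$ are cocompact lattices in $G(F_{\sigma_0})=\SU(n,1)$, which acts on the ball $\B$.
By Landherr's theorem, every commensurability class of cocompact lattices of simple type arises in this way.
We put
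$$
\Ga_n(N)=\{\ga\in G(F)\cap\SL_m(\CO_E):\ga\equiv1\bmod N\}.
$$
This group is torsion-free for $N\ge3$.

\begin{theorem}\label{A}
There are constants $A,C>0$, depending only on $E$, with the following property.
If $N\ge2$ and $n\ge N^A$, then every congruence subgroup $\Ga\supset\Ga_n(N)$ satisfies
$$
\cl(\Ga)\le CN^4.
$$
In particular, the Malcev Lie algebra of $\Ga$ is finite dimensional.
\end{theorem}

\begin{theorem}\label{B}
Let $n\ge21$.
There are an $\CO_E$-lattice $L\subset V$ and a congruence subgroup $\Ga$ preserving $L$ with the following property.
For every prime $\p$ of $F$ which does not split in $E$, the groups
$$
\Ga(\p^k)=\ker\big(\Ga\to\GL(L/\p^kL)\big)
$$
satisfy $\cl(\Ga(\p^k))\le2$ for all $k$, and $b_1(\Ga(\p^k))\to\infty$ as $k\to\infty$.
\end{theorem}

\begin{theorem}\label{C}
For every $q$ there are $N\ge 3$ and $n_1$ such that $\cl(\Ga_n(N))\ge q$ for all $n\ge n_1$.
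Hence $q\le\cl(\Ga_n(N))<\infty$ for all large $n$.
\end{theorem}

\subsection{Automorphic forms}
Let $\Ga$ be a torsion-free congruence subgroup and let $I\subset\C[\Ga]$ be the augmentation ideal.
Let $\CO_k$ be the space of holomorphic sections of the $k$-th power of the canonical bundle of $\B$.
Put $M_{k,q}=\{f\in\CO_k:I^qf=0\}$, $M_k=M_{k,1}$ and $\Gr M_{k,q}=M_{k,q}/M_{k,q-1}$.
The order-lowering map sends $f$ to
$(\ga_1,\dots,\ga_{q-1})\mapsto(\ga_1-1)\cdots(\ga_{q-1}-1)f$.

\begin{proposition}
Assume that $c=\cl(\Ga)$ is finite, as in Theorems \ref{A} and \ref{B}.
\begin{enumerate}[\rm (a)]
\item For $k\ge2$ the order-lowering map identifies $\Gr M_{k,q}$ with $R_{q-1}(\Ga)\otimes M_k$, and
$$
\sum_{q\ge1}\dim\Gr M_{k,q}\ t^{q-1}=\dim M_k\prod_{j=1}^c(1-t^j)^{-\dim\h_j}.
$$
\item For all but finitely many primes $p$, the pro-$p$ completion of $\Ga$ is nilpotent of class at most $c$.
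\item For every $r$, each representation in an irreducible component of $\Hom(\Ga,\GL_r(\C))$ through the trivial representation has nilpotent image of class at most $c$.
\end{enumerate}
\end{proposition}

\prf
(a) Since $\B$ is Stein, Kodaira vanishing on $\Ga\bs\B$ gives $H^1(\Ga,\CO_k)=0$.
Hence $\operatorname{Ext}^1_{\C[\Ga]}(\C[\Ga]/I^j,\CO_k)=0$ for all $j$, and so $\Gr M_{k,q}=\Hom(I^{q-1}/I^q,M_k)$; compare \cite[Section 2.1]{Dei}.
By Quillen's theorem \cite{Qu}, $\bigoplus_j I^j/I^{j+1}=U(\gr(\Ga))=U(\h)$.
Now apply the Poincar\'e--Birkhoff--Witt theorem.

(b) This holds for all $p$ not dividing the order of $C^{c+1}\Ga/C^{c+2}\Ga$.

(c) Let $J$ be the maximal ideal of the local ring of the reduced component at the trivial representation.
The tautological representation takes values in $1+{\rm M}_r(J)$.
This group is residually torsion-free nilpotent, so the representation kills $C^{c+1}\Ga$.
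\qed

\section{Theta series}
\subsection{Generalities}
From now on $g\ge3$ is an integer and $n\ge3g$.
Let $\A$ be the adele ring of $F$, and let $[G]=G(F)\bs G(\A)$ carry its invariant probability measure.
Let $H$ be the direct limit of the spaces $H^1(\Ga)$ over all congruence subgroups.
We identify its elements with harmonic forms.
It is a smooth $G(\A_\fin)$-module, and $H^1(\Ga)$ is the space of invariants of the closure of $\Ga$.

Fix $\delta\in E^\times$ with $\ol\delta=-\delta$ and a non-trivial character $\psi$ of $\A/F$.
Let $\fc$ be the largest fractional ideal of $F$ on whose closure in $\A_\fin$ the character $\psi$ is trivial.
For a non-degenerate hermitian space $W$ over $E$, the space $W\otimes_EV$ carries the symplectic form $\tr_{E/F}(\delta(w,w')(v,v'))$.
Let $\omega(W)$ be the space of smooth functions on its adelic Heisenberg group which have central character $\psi$ and are left invariant under the rational points.
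It has the $L^2$ inner product and the functional $\Theta$ of evaluation at $1$.
The group $G(\A)$ acts by the Weil representation \cite{Ku,MVW}, and $G(F)$ preserves $\Theta$.
These data are functorial for isometries of $W$, and they take orthogonal sums to tensor products.

At the finite places we use a mixed model.
The form $|y_1|^2+|y_2|^2+|y_3|^2$ has isotropic vectors $e,f$ over $\A_\fin$ with $\delta(e,f)=1$.
Fix such a pair, and let $e_j,f_j$ be its copy in the coordinates $3j-2,3j-1,3j$, for $1\le j\le g$.
With respect to $e_1,\dots,e_g,f_1,\dots,f_g$, and acting trivially on their orthogonal complement $V^0$, we have the elements
$$
u(b)=\begin{pmatrix}1&b\\ &1\end{pmatrix},\qquad
u^-(b)=\begin{pmatrix}1& \\ b&1\end{pmatrix},\qquad
l(Y)=\begin{pmatrix}Y& \\ &{}^t\ol Y^{-1}\end{pmatrix}
$$
of $G(\A_\fin)$.
Here $b$ is hermitian and $\det Y=1$.

Put $W_\fin=W\otimes_F\A_\fin$.
Let $\omega_\infty(W)$ be the archimedean factor of $\omega(W)$, and let $\omega_0(W)$ be the smooth Heisenberg representation attached to $W_\fin\otimes V^0$.
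Then $\omega(W)$ is the space of locally constant, compactly supported functions
$$
\ph:W_\fin^g\to\omega_\infty(W)\otimes\omega_0(W).
$$
Writing $(x,x)$ for the Gram matrix of $x\in W_\fin^g$, we have
\begin{equation}\label{model}
u(b)\ph(x)=\psi(\tr b(x,x))\ph(x),\quad
l(Y)\ph(x)=\ph(xY),\quad
(\iota\ph)(\iota x)=\iota_*\ph(x).
\end{equation}
Here $\iota$ is an isometry, and $\iota_*$ is a tensor product of unitary maps on $\omega_\infty$ and $\omega_0$.
The element $u^-(b)$ acts as the conjugate of $u(-b)$ by the Fourier transform.

Let $\ell$ be a hermitian line.
At each real place the Fock model of $\omega(\ell)$ consists of polynomials in variables $z_0,\dots,z_n$, one for each coordinate of $V$.
Let $\ft$ be the complexified cotangent space of $\B$ at the origin, with basis $d\zeta_j,d\ol\zeta_j$.
Define $\xi_\ell\in\omega_\infty(\ell)\otimes\ft$ to be the vacuum $1$ at all $\sigma\ne\sigma_0$, and to be
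$$
\sum_{j=1}^nz_j\otimes d\zeta_j\qquad\text{or}\qquad\sum_{j=1}^nz_j\otimes d\ol\zeta_j
$$
at $\sigma_0$.
The sign of $\ell$ at $\sigma_0$ determines which of the two is invariant under the maximal compact subgroup, and we take that one.
Put $T(\ell)=\xi_\ell\otimes\omega_0(\ell)$, and let $\CS(\ell)$ be the space of locally constant, compactly supported functions $\ell_\fin^g\to T(\ell)$.
For $\ph\in\CS(\ell)$, the function $\theta_\ell(\ph)(h)=\Theta(h\ph)$ on $[G]$ defines a closed holomorphic or antiholomorphic $1$-form \cite[Chapter VIII]{BW}.
We use the following known result.

\begin{theorem}[{\cite[Section 7]{BMM}; see also \cite[Proposition 4.13]{Liu}}]\label{span}
The space $H$ is spanned by the forms $\theta_\ell(\ph)$, where $\ell$ runs over the hermitian lines of all signatures and $\ph\in\CS(\ell)$.
\end{theorem}

The references state this for $\U(V)$ and theta lifts of characters of $\U(\ell)$.
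On restriction to $G$ the splitting characters disappear, and the integral over $\U(\ell)$ is a finite sum of forms as above.

A \emph{frame} of $W$ is an ordered orthogonal decomposition $\CF=(\ell_1,\dots,\ell_q)$ into lines.
For $q\le n$ put $\xi_\CF=\xi_{\ell_1}\wedge\dots\wedge\xi_{\ell_q}$, which is non-zero.
The wedge product identifies $T(\ell_1)\otimes\dots\otimes T(\ell_q)$ with
$$
T(\CF)=\xi_\CF\otimes\omega_0(W)\ \subset\ \omega_\infty(W)\otimes{\textstyle\bigwedge^q}\ft\otimes\omega_0(W).
$$
We call $W$ \emph{definite} if it is positive or negative definite at each real place.
In that case the coefficients of $\xi_\CF$ are the $q\times q$ minors of a matrix of Fock variables, on which $\U(W)$ acts by a character.
So $T(\CF)$ does not depend on $\CF$, and we denote it by $T(W)$.

\subsection{Inner products}
\begin{lemma}\label{vanish}
Let $Z$ be a hermitian space of dimension $r=2$ or $4$ which is not hyperbolic.
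Then $I(\Phi)=\int_{[G]}\Theta(h\Phi)\,dh$ vanishes for all $\Phi\in\omega(Z)$.
\end{lemma}

\prf
First let $Z$ be anisotropic.
We only use that $V$ is anisotropic of dimension $m\ge2r$.
The function $h'\mapsto |I(h'\Phi)|$ is bounded on $\U(Z)(\A)$, since the rational points are cocompact.
Choose a split prime $\p$ of large norm $p$, and fix the component of $\Phi$ away from $\p$.
Then $I$ is an $\SL_m(F_\p)$-invariant distribution on the $r\times m$ matrices over $F_\p$.

For a lattice $\La\subset F_\p^r$ let $1_\La$ be the indicator function of $\La^m$, and put $J(\La)=\vol(\La)^{-m/2}I(1_\La)$.
The functions $\vol(\La)^{-m/2}1_\La$ form one $\GL_r(F_\p)$-orbit up to phases, so $J$ is bounded.
The matrices of rank $r$ form one $\SL_m(F_\p)$-orbit, on which $I$ is a multiple of Haar measure.
Apply this to the set of matrices whose columns generate $\La$.
M\"obius inversion gives
$$
\sum_{\p\La\subset\La'\subset\La}\mu(\La',\La)\,[\La:\La']^{-m/2}J(\La')=c\,\vol(\La)^{m/2},
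$$
and $c=0$ because the left side is bounded.
The coefficients with $[\La:\La']=p^k$ have total size $O(p^{k(r-1)-km/2})$.
For large $p$ we get $\sup|J|\le\frac12\sup|J|$, so $J=0$.
The functions $1_\La$ span the $\SL_m(\CO_{F_\p})$-invariant test functions, and therefore $I=0$.

Otherwise $Z$ is the sum of a hyperbolic plane and an anisotropic plane $Z_0$.
In the corresponding mixed model, $\Theta$ is a sum over $y\in V$ of theta functionals for $Z_0$.
After unfolding, each term contains an integral of a theta function for $Z_0\otimes y^\perp$ over $[\SU(y^\perp)]$.
This vanishes by the first case.
\qed

\begin{proposition}\label{rallis}
Let $W',W$ be hermitian spaces of dimension $r\le2$, and let $\Phi'\in\omega(W')$, $\Phi\in\omega(W)$.
If $r=2$, assume that there is a finite place at which $(x,x)\ne0$ for all $x$ in the support of $\Phi$.
Then
$$
\int_{[G]}\Theta(h\Phi')\ol{\Theta(h\Phi)}\,dh=\sum_{\iota:W'\to W}\ip{\iota\Phi',\Phi},
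$$
where the sum runs over all isometries.
\end{proposition}

\prf
Put $Z=W'\oplus(-W)$.
If $W'\not\cong W$, then $Z$ is not hyperbolic and Lemma \ref{vanish} applies.

Otherwise the integrand is a theta series over $V^r$.
Its average over $[G]$ equals its average over $[\U(V)]$.
Indeed, the determinant is surjective on the stabilizer of each point of $V^r$, so by unfolding the series is orthogonal to every non-trivial character of the determinant.

As $m>2r$, the Siegel--Weil formula holds in its absolutely convergent form \cite{We}.
It says that the average equals $\sum_Y\lambda_Y(\Phi'\otimes\ol\Phi)$.
Here $Y$ runs over the maximal isotropic subspaces of $Z$, and $\lambda_Y$ is integration over $(Y\otimes V)\bs(Y\otimes V)(\A)$.
The graph of an isometry $\iota$ contributes $\ip{\iota\Phi',\Phi}$.
Any other $Y$ is a sum of isotropic lines $Y_1\subset W'$ and $Y_2\subset W$, and contributes $\lambda_{Y_1}(\Phi')\ol{\lambda_{Y_2}(\Phi)}$.
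The functional $\lambda_{Y_2}$ is $G(\A)$-invariant.
By the assumption and (\ref{model}), the average of $\Phi$ over a large compact group of elements $u(b)$ is zero.
So $\lambda_{Y_2}(\Phi)=0$.
\qed

Let $W$ be a plane with frames $\CF,\CF'$.
If $W$ is indefinite at the real place $\sigma$, let $P_+,P'_+$ be the projections onto the lines of $\CF,\CF'$ which are positive at $\sigma$.
Define $\rho_\sigma\ge0$ by $\cosh^2\rho_\sigma=\sigma(\tr P_+P_+')$.
This is the hyperbolic distance of the two lines in the disc of positive lines.
At the definite places put $\rho_\sigma=0$.
Set
$$
\Delta(\CF,\CF')=\prod_\sigma\cosh\rho_\sigma.
$$
Let $\kappa$ be the K\"ahler form of $\B$.
Let $B$ be the hermitian form on $\omega_\infty(W)\otimes\bigwedge^2\ft$ given by the inner product on the first factor and by $\alpha\wedge\ol\beta\wedge\kappa^{n-2}/\kappa^n$ on the second.

\begin{lemma}\label{arch}
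One has $|B(\xi_\CF,\xi_{\CF'})|=b_W\,\Delta(\CF,\CF')^{-m}$ with a constant $b_W>0$.
\end{lemma}

\prf
We work at one real place.
The Fock space is a tensor product of $m$ spaces of polynomials in two variables $z_j,z_j'$, one variable for each line of $\CF$.
At a definite place, a change of frame multiplies the local factor of $\xi_\CF$ by a phase.
Moreover $B$ is definite on forms of type $(2,0)$ or $(0,2)$.

At an indefinite place, up to order and phases, the change of frame acts on each factor by $S=\exp(\rho(zz'-\partial_z\partial_{z'}))$.
With $c=\cosh\rho$ and $\tau=\tanh\rho$ one has
$$
\ip{S1,1}=c^{-1},\quad\ip{Sz,z}=\ip{Sz',z'}=c^{-2},\quad\ip{S1,zz'}=-\ip{Szz',1}=\tau c^{-1}.
$$
This gives the factor $c^{-m}$ for $\sigma\ne\sigma_0$.
At $\sigma_0$ we have $\xi_\CF=\pm\sum_{j,k} z_jz'_k\,d\zeta_j\wedge d\ol\zeta_k$.
On forms of type $(1,1)$ the pairing is a multiple of $\sum_{j\ne k}(\alpha_{jj}\ol{\beta_{kk}}-\alpha_{jk}\ol{\beta_{jk}})$.
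So the local factor is a constant multiple of
$$
n(n-1)\big(-\tau^2c^{-2}-c^{-4}\big)c^{-(m-2)}=-n(n-1)c^{-m}.
$$
\qed

\subsection{Coefficients}
A point $x\in W_\fin^g$ is called \emph{regular} if its components generate an open $\widehat\CO_E$-submodule of $W_\fin$.
This module is the closure of a lattice $\La_x\subset W$.
We do not distinguish lattices from their closures.
Orthogonal projections of regular points are regular.

\begin{proposition}\label{coef}
For each hermitian line $\ell$ and each regular $x\in\ell_\fin^g$ there is a unique linear map $c_{\ell,x}:H\to T(\ell)$ such that
$$
c_{\ell,x}(\theta_{\ell'}(\ph))=\sum_{\iota:\ell'\to\ell}(\iota\ph)(x)
$$
for all $\ell'$ and $\ph$.
The sum is finite.
The maps $c_{\ell,x}$ separate the points of $H$.
\end{proposition}

For $w\in H^{\otimes q}$, a hermitian space $W$ of dimension $q\le n$ and a regular $x\in W_\fin^g$, we then define a function on frames by
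$$
z_{w,x}(\CF)=(c_{\ell_1,x_1}\otimes\dots\otimes c_{\ell_q,x_q})(w)\ \in\ T(\CF).
$$
Here $\CF=(\ell_1,\dots,\ell_q)$, and $x_i$ is the projection of $x$ to $\ell_i$.
The wedge product is alternating.
So if $w$ is antisymmetric in two adjacent slots, then $z_{w,x}$ is \emph{symmetric} in the corresponding lines.

\begin{proposition}\label{rel}
Let $w\in H\otimes H$ have cup product zero, let $W$ be a plane, and let $x\in W_\fin^g$ be regular.
Then $z=z_{w,x}$ is bounded, and for every frame $\CF_0$,
$$
\sum_\CF B(z(\CF),\xi_{\CF_0})=0.
$$
The sum converges absolutely in the completion of $\omega_0(W)$.
If $W$ is definite, this means $\sum_\CF z(\CF)=0$.
\end{proposition}

\prf
We prove the two propositions together, with $r=\dim W$ equal to $1$ and $2$ respectively.
For $r=1$ let $B$ be the inner product and let $\Delta=1$.
Let $\ph$ be a locally constant, compactly supported function on $W'^g_\fin$ with values in $T(\CF')$, where $\CF'$ is a frame of a space $W'$ of dimension $r$.

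For regular $x$, the number of isometries $\iota:W'\to W$ with $\iota\CF'=\CF$ and $(\iota\ph)(x)\ne0$ is bounded independently of $\CF$.
Indeed, $\iota^{-1}\La_x$ is a sublattice of fixed index in a fixed lattice.
Two such isometries with the same sublattice differ by an isometry of $\La_x$ which is a scalar on each line of $\CF$, and these scalars are roots of unity.
This proves the finiteness and boundedness assertions.

Next, the series
$$
\Sigma_\ph(x)=\sum_\iota B((\iota\ph)(x),\xi_{\CF_0})
$$
converges absolutely in $L^1$ on compact sets.
By Lemma \ref{arch} it suffices to see that for a lattice $\La\subset W$,
$$
\sum_{\ga\in\U(W)(F)}\Delta(\ga\CF_0,\CF_0)^{-m}\,[\La:\La\cap\ga\La]^{-g}<\infty.
$$
This sum is bounded by a multiple of the corresponding integral over $\U(W)(\A)$.
By the Cartan decomposition the local integrals converge, and the one at $\p$ is $1+O({\rm N}\p^{1-g})$.
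Since $g\ge3$, their product is finite.

Now let $\alpha(h)=\sum_\ph\Theta(h\ph)$ be a finite sum of such theta forms, and put $\Sigma=\sum_\ph\Sigma_\ph$.
For $r=1$ assume that $\alpha=0$.
For $r=2$ let $\alpha$ be the exact form obtained from $w$ by the wedge product.
In both cases $\alpha$ pairs to zero with every theta form built from $\xi_{\CF_0}$, as these forms are closed.
By Proposition \ref{rallis}, $\Sigma$ is orthogonal to all test functions, where for $r=2$ their support has to avoid a closed null set.
So $\Sigma=0$ almost everywhere.

The terms of $\Sigma$ are invariant under one open subgroup of $\SL_g(\widehat\CO_E)$.
Since $g>r$, the proportion of $g$-tuples which fail to generate a local lattice at $\p$ is $O({\rm N}\p^{-2})$.
Hence almost all points are regular, and the orbit of each regular point under the open subgroup has positive measure.
So $\Sigma$ converges absolutely and vanishes at every regular point.

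For $r=1$ this and Theorem \ref{span} show that $c_{\ell,x}$ is well defined.
For $r=2$ it is the asserted relation, after collecting the isometries according to the frame $\iota\CF'$.
Finally, if all coefficients of $\eta=\sum_\ell\theta_\ell(\ph_\ell)$ vanish, then Proposition \ref{rallis} gives
$\|\eta\|^2=\sum_\ell\int\ip{c_{\ell,x}(\eta),\ph_\ell(x)}\,dx=0$.
\qed

\subsection{The level}
Let $\fd$ be the different of $E/F$, so that $\fd^2$ comes from an ideal of $F$.
Let $\fB$ be the set of hermitian $g\times g$ matrices with diagonal entries in $\widehat\CO_F$ and other entries in $\fd^{-1}\widehat\CO_E$.
Under the trace pairing it is dual to the integral hermitian matrices.

Let $\m\subset\CO_F$ be a non-zero ideal.
We say that a congruence subgroup $\Ga$ has \emph{$g$-level $\m$} if its closure in $G(\A_\fin)$ contains
$$
u(\m\fB),\qquad u^-(\m\fd^2\fB),\qquad\{l(Y):Y\in\SL_g(\widehat\CO_E),\ Y\equiv1\bmod\m\}.
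$$
By strong approximation, $\Ga_n(N)$ has $g$-level $(DN)$.
The integer $D$ depends only on $E$, through $\delta$ and the denominators of $e$ and $f$.

For a line $\ell$ and a regular $x\in\ell_\fin^g$, let $\n(x)$ be the fractional ideal of $F$ generated by the $(v,v)$ with $v\in\La_x$.
As $\La_x$ is locally principal, the entries of $(x,x)$ generate $\n(x)\widehat\CO_E$.
Let
$$
\fa(\ell,x)\ \subset\ H_1(\Ga)=\h_1
$$
be the space of linear forms on $H^1(\Ga)$ which factor through $c_{\ell,x}$.
Call $(\ell,x)$ \emph{admissible} if $\fc\m\subset\n(x)\subset\fc\m^{-1}$.

\begin{lemma}\label{level}
Let $\Ga$ have $g$-level $\m$.
\begin{enumerate}[\rm (a)]
\item If $\fa(\ell,x)\ne0$, then $\n(x)\subset\fc\m^{-1}$.
\item On $H^1(\Ga)$ one has $c_{\ell,xY}=c_{\ell,x}$ for all $Y\in\SL_g(\widehat\CO_E)$ with $Y\equiv1\bmod\m$.
\item The spaces $\fa(\ell,x)$ with $(\ell,x)$ admissible span $\h_1$.
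\end{enumerate}
\end{lemma}

\prf
Parts (a) and (b) follow from (\ref{model}).
For (c) let $0\ne\eta\in H^1(\Ga)$.
We have to find an admissible pair with $c_{\ell,x}(\eta)\ne0$.

For a prime $\p$, let $\pi_\p$ be the identity minus the average over $u(\p^{-1}\m^{-1}\fB_\p)$.
We claim that $\pi_\p$ is injective on the vectors of $H$ fixed by $u^-(\m\fd^2\fB_\p)$.
A vector in the kernel is fixed by both groups.
Using off-diagonal entries of $b,b'$, we find $u(b)u^-(b')$ in its stabilizer which acts on the span of $e_1,f_2$ with trace $2+\beta\beta'$, where $\beta\beta'$ generates $\p^{-1}\CO_{E,\p}$.
So the stabilizer in $G(F_\p)$ is open and unbounded.
By the theorem of Tits \cite{Pr} it is all of $G(F_\p)$.
By strong approximation, the corresponding $1$-form is then invariant under a dense subgroup of $\SU(n,1)$, so it is zero.
This proves the claim.

Write $\eta=\sum_\ell\theta_\ell(\ph_\ell)$ with pairwise non-isometric lines.
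Choose a finite set $S$ of primes, containing those which occur in $\m$ or $\fc$.
Take $S$ so large that each $\ph_\ell$ is a function of $x_S$ times the indicator function of $\La_\ell^g$ outside $S$, where the lattice $\La_\ell$ has trivial norm ideal outside $S$.
By the claim, $\prod_{\p\in S}\pi_\p\eta\ne0$, so this class has a non-zero coefficient.
By (\ref{model}) we get a pair $(\ell,x)$ with $\n(x)\supset\fc\m$ at all primes of $S$ and
$$
c_{\ell,x}(\eta)=\sum_{\iota\in\U(\ell)(F)}(\iota\ph_\ell)(x)\ne0.
$$
Split this sum into cosets of the group of $S$-units in $\U(\ell)(F)$.
After translating $x$ by an isometry, the sum over the trivial coset is non-zero.
Now replace $x$ outside $S$ by a tuple which generates $\La_\ell$.
This does not change the sum over the trivial coset, and it makes all other terms vanish.
The new pair is admissible by (a).
\qed

\begin{lemma}\label{position}
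Let $\Ga$ have $g$-level $\m$, and let $(\ell_i,x_i)$ be admissible pairs for $1\le i\le q$, where $q\le g$.
Put $W=\ell_1\oplus\dots\oplus\ell_q$.
After changing each $x_i$ as in Lemma \ref{level}\,(b), the point $x=x_1+\dots+x_q$ is regular and
$$
\m\bigoplus_i\La_{x_i}\ \subset\ \La_x\ \subset\ \bigoplus_i\La_{x_i}.
$$
Let $w\in H^1(\Ga)^{\otimes q}$, and let $P$ be the projection onto a line of a frame in the support of $z_{w,x}$.
Then
$$
\n(Px)\subset\fc\m^{-1}\qquad\text{and}\qquad\m^4P\La_x\subset\La_x.
$$
\end{lemma}

\prf
At a place of $E$ choose generators of the $\La_{x_i}$.
Then $x$ is a $q\times g$ matrix with primitive rows.
If the place does not divide $\m$, replace the rows by standard basis vectors.
Otherwise take the Smith normal form, and replace the diagonal entries lying in $\m$ by a generator of $\m$.
In both cases the new rows are primitive and congruent to the old ones modulo $\m$.
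So they are obtained by changes of the allowed kind, and the cokernel of the new matrix is killed by $\m$.

The inclusion $\n(Px)\subset\fc\m^{-1}$ is Lemma \ref{level}\,(a).
For a lattice $\La$ put $\La^\vee=\{v:(v,\La)\subset\fc\CO_E\}$.
Since $(Pv,v')=(Pv,Pv')$, we get
$$
\m P\La_x\ \subset\ \La_x^\vee\ \subset\ \m^{-1}\bigoplus_i\La_{x_i}^\vee\ \subset\ \m^{-2}\bigoplus_i\La_{x_i}\ \subset\ \m^{-3}\La_x.
$$
\qed

The lemma and its proof apply to each prime of $F$ separately.

\section{Cycles of frames}
\subsection{Planes}
\begin{proposition}\label{plane}
Let $w\in H\otimes H$ be antisymmetric with cup product zero.
Let $W$ be a plane and let $x\in W_\fin^g$ be regular.
Let $Q\in\N$, and suppose that $Q\tr(PP')\in\CO_F$ for all projections $P,P'$ onto lines of frames in the support of $z_{w,x}$.
Then $z_{w,x}=0$ in each of the following cases:
\begin{enumerate}[\rm (a)]
\item $Q=1$ and $n\ge21$;
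\item $W$ is not definite, $Q\ge2$ and $n\ge Q^{A_0}$, where $A_0$ depends only on $d$.
\end{enumerate}
\end{proposition}

\prf
The function $z=z_{w,x}$ is symmetric, so we consider frames up to order.
Let $\CF\ne\CF'$ lie in its support, and put $t=\tr(PP')$.
At a definite place $0<\sigma(t)<1$.
At an indefinite place $|\sigma(t(1-t))|=\cosh^2\rho_\sigma\sinh^2\rho_\sigma\neq0$.
In both cases $|\sigma(t(1-t))|\le\frac14\cosh^6\rho_\sigma$.
On the other hand,
$$
\prod_\sigma|\sigma(t(1-t))|\ \ge\ Q^{-2d}.
$$
For $Q=1$ we conclude that $\Delta(\CF,\CF')\ge2^{d/3}$.
If $W$ is definite this is impossible.
The support then has at most one element, and Proposition \ref{rel} gives $z=0$.

So let $W$ be not definite.
There is an indefinite place with $\cosh\rho_\sigma\sinh\rho_\sigma\ge Q^{-d}$.
At this place $\rho_\sigma\ge\frac12Q^{-d}$, and we also get $\Delta(\CF,\CF')^4\ge1+Q^{-2d}$.

Regard frames as points in the product of the discs of the indefinite places.
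The polydiscs of radius $s=\frac14Q^{-d}$ around the points of the support are disjoint.
Normalize the area so that a disc of radius $s$ has area $\sinh^2s$.
Then $\cosh^{-3}\rho$ has integral $2$.
Comparing the sum with the integral, we get
$$
\sum_{\CF}\Delta(\CF,\CF_0)^{-3}\ \le\ \Big(\frac{2e^{3s}}{\sinh^2s}\Big)^d\ \le\ (68\,Q^{2d})^d,
$$
where $\CF$ runs over the support.
For $\CF_0$ in the support it follows that $\sum_{\CF\ne\CF_0}\Delta(\CF,\CF_0)^{-m}\le\vartheta$, with
$$
\vartheta=(68\cdot2^{-(m-3)/3})^d\qquad\text{or}\qquad
\vartheta=(68\,Q^{2d})^d(1+Q^{-2d})^{-(m-3)/4}
$$
in case (a) or (b) respectively.
In both cases $\vartheta<1$.
Proposition \ref{rel} and Lemma \ref{arch} give $\sup\|z\|\le\vartheta\sup\|z\|$.
Since $z$ is bounded, $z=0$.
\qed

\subsection{The Tits building}
Let $W$ be a definite hermitian space of dimension $q$.
Its frames correspond to complete flags, that is, to the chambers of the Tits building of $\GL(W)$.
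A \emph{panel} is the set of frames which agree with a given frame outside two adjacent positions.
A \emph{cycle} is a finitely supported, vector-valued function on frames whose sum over each panel is zero.
The scalar cycles form the Steinberg module.
By a \emph{first line} of a cycle we mean the first line of a frame in its support.

\begin{lemma}\label{first}
Let $(\ell_1,\dots,\ell_q)$ lie in the support of a cycle $z$.
Then each of the spaces $\ell_1+\dots+\ell_k$ is spanned by first lines of $z$.
\end{lemma}

\prf
We use induction on $q$, the case $q=1$ being clear.
For $k<q$, apply the induction hypothesis to the cycle $z(\,\cdot\,,\ell_{k+1},\dots,\ell_q)$.
Suppose that the first lines do not span $W$.
By the case $k=q-1$, their span equals $\ell_q^\perp$ for every frame in the support.
So all these frames have the same last line.
A panel in the last two positions then meets the support at most once, which forces $z=0$.
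\qed

\begin{proposition}\label{spread}
Let $z\ne0$ be a cycle which, if $q\ge2$, is symmetric in its last two lines.
For every $0\ne v\in W$ there is a frame in the support of $z$ none of whose lines is orthogonal to $v$.
\end{proposition}

\prf
This is clear for $q=1$, so let $q\ge2$.
We claim that some first line is neither equal to $Ev$ nor orthogonal to $v$.

Assume the contrary.
Then all first lines are stable under the reflection in $v$.
By Lemma \ref{first}, so are all lines of all frames in the support.
Hence each of these frames contains the line $Ev$.
Take such a frame and a panel which involves the position of $Ev$.
This panel meets the support in at most two frames, which differ by a transposition.
So $z$ changes sign when $Ev$ is exchanged with a neighbour.
We can therefore move $Ev$ to the last position without leaving the support.
There the sign change contradicts the symmetry of $z$.
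This proves the claim.

Let $\ell$ be a first line as in the claim.
The projection of $v$ to $\ell^\perp$ is non-zero.
The proposition follows by induction, applied to this projection and the cycle $z(\ell,\,\cdot\,)$ on $\ell^\perp$.
\qed

\subsection{Bounded class}
We now prove Theorem \ref{A}.
The group $\Ga$ has $g$-level $(M)$ with $M=DN$, for any $g$ with $9\le3g\le n$.
By Minkowski's theorem there is a constant $C_1\ge2$ such that every $\CO_E$-lattice $\La$ of rank one contains a vector $v_0$ with $[\La:\CO_Ev_0]\le C_1^d$.
We take
$$
q=g=\lfloor C_1M^4\rfloor+1.
$$
Choose $A$ so that $n\ge N^A$ implies $n\ge3g$ and $n\ge M^{8A_0}$.
It suffices to show that $\h_q=0$.

The \emph{type} of a hermitian line is the family of its signs at the real places.
Let $(\ell_1,x_1)$ and $(\ell_2,x_2)$ be admissible pairs of different types.
Then $W=\ell_1\oplus\ell_2$ is not definite.
Choose $x$ as in Lemma \ref{position}.
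For every $w\in\h_2^*$, Proposition \ref{plane}\,(b) applies with $Q=M^8$ and gives $z_{w,x}=0$.
Hence
$$
[\fa(\ell_1,x_1),\fa(\ell_2,x_2)]=0.
$$
By Lemma \ref{level}\,(c), $\h$ is therefore a sum of mutually commuting subalgebras, one for each type.

Suppose that $\h_q\ne0$.
Then there are admissible pairs $(\ell_i,x_i)$, all of one type, and $a_i\in\fa(\ell_i,x_i)$ with $[a_1,[a_2,\dots,a_q]]\ne0$.
Choose a linear form $\lambda$ which does not vanish on this bracket, and let $w$ be the tensor (\ref{dynkin}).
The space $W=\ell_1\oplus\dots\oplus\ell_q$ is definite.
Choose $x$ as in Lemma \ref{position}.
Then $z=z_{w,x}$ takes values in $T(W)$, is non-zero at $(\ell_1,\dots,\ell_q)$, and is symmetric in its last two lines.

The function $z$ is a cycle.
Its support is finite, since the projections $P$ which occur have bounded denominators by Lemma \ref{position} and are bounded at every real place.
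Given a panel, apply the coefficient maps of its $q-2$ fixed lines to $w$.
The result has cup product zero in the two remaining slots.
So the sum of $z$ over the panel vanishes by Proposition \ref{rel}.

Since $\n(x_1)\supset M\fc$, there is $0\neq v_0\in\La_{x_1}$ with
$|{\rm N}_{F/\Q}(v_0,v_0)|^{1/d}\le C_1M({\rm N}\fc)^{1/d}$.
The vector $v=Mv_0$ lies in $\La_x$.
By Proposition \ref{spread} there is a frame in the support of $z$, with projections $P_1,\dots,P_q$, such that all $P_iv$ are non-zero.
By Lemma \ref{position}, the numbers $(P_iv,P_iv)$ are non-zero elements of $M^{-1}\fc$.
Their sum is $(v,v)$, and at each real place they all have the same sign.
As the geometric mean is superadditive,
$$
qM^{-1}({\rm N}\fc)^{1/d}\ \le\ \sum_{i=1}^q|{\rm N}_{F/\Q}(P_iv,P_iv)|^{1/d}\ \le\ |{\rm N}_{F/\Q}(v,v)|^{1/d}\ \le\ C_1M^3({\rm N}\fc)^{1/d}.
$$
So $q\le C_1M^4$, contrary to the choice of $q$.
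Theorem \ref{A} follows.
\qed

\subsection{Prime power level}
We prove Theorem \ref{B}, taking $g=3$.

\begin{lemma}
There are $L$ and $\Ga$ such that, for every prime $\p$, the group $\Ga(\p^k)$ has $g$-level $\p^k$ and $b_1(\Ga(\p^k))\to\infty$.
\end{lemma}

\prf
By Hecke's theorem on the different, the class of $\fc$ is a square.
So there is a line $\ell$ with a lattice $\La$ of norm ideal $\fc$.
The roots of unity of $E$ act on $T(\ell)$ by linearly independent operators, since at a split place they act by distinct dilations.
Hence they fix a vector $\tau\ne0$.
Let $\ph\in\CS(\ell)$ be $\tau$ times the indicator function of $\La^g$, and put $\eta=\theta_\ell(\ph)$.
If $\La_x=\La$, then $c_{\ell,x}(\eta)$ is a positive multiple of $\tau$.
So $\eta\ne0$.

The Fourier transform of $\ph$ is supported on $(\fd^{-1}\La)^g$.
Thus $\ph$ is fixed by $u(\fB)$, $u^-(\fd^2\fB)$ and $l(\SL_g(\widehat\CO_E))$.
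These groups preserve the lattice $L$ whose closure is the sum of $\bigoplus_j(\widehat\CO_Ee_j\oplus\fd\widehat\CO_Ef_j)$ and a lattice in $V^0$.
Let $\Ga$ be the stabilizer of $\ph$ and $L$ in $G(F)$.
Then $\Ga(\p^k)$ has $g$-level $\p^k$.

Every $G(F_\p)$-translate of $\eta$ lies in some $H^1(\Ga(\p^k))$.
These translates span a space of infinite dimension.
Otherwise $G(F_\p)$ would fix $\eta$, which was excluded in the proof of Lemma \ref{level}.
\qed

Now let $\p$ be non-split, let $|\cdot|$ be the absolute value of the field $E_\p$, and let $\h=\h(\Ga(\p^k))$.
In this section a \emph{pair} is an $(\ell,x)$ with $\n(x)=\fc$ away from $\p$.
By Lemma \ref{level}, the spaces $\fa(\ell,x)$ of pairs span $\h_1$.

Write $x_\p=vy$, with $v\in\ell_\p$ and a primitive row $y\in\CO_{E_\p}^g$.
We call $r=|(v,v)|$ the \emph{size} of the pair, and the projective class of $y$ its \emph{direction}.
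Directions carry the ultrametric distance $|y\wedge y'|$.
The sizes of the pairs with $\fa(\ell,x)\neq0$ are bounded above.

\begin{lemma}\label{move}
Let $(\ell_1,x_1)$ and $(\ell_2,x_2)$ be pairs with sizes $r_1\ge r_2$ and distinct directions $y_1,y_2$.
Then $[\fa(\ell_1,x_1),\fa(\ell_2,x_2)]$ lies in a sum of spaces $[\fa(\ell_1',x_1'),\fa(\ell_2',x_2')]$ in which the size $r'$ and the direction $y'$ of each new pair satisfy
\begin{itemize}
\item $r'>r_1$, if $r_1>r_2$;
\item $r'>r_1$ or $|y'\wedge y_1|>|y_2\wedge y_1|$, if $r_1=r_2$.
\end{itemize}
\end{lemma}

\prf
Apply Lemma \ref{position} away from $\p$.
The point $x=x_1+x_2$ is then regular, and $\La_x=\La_x^\vee$ away from $\p$.
Let $P_1$ be the projection onto $\ell_1$.
For $w\in\h_2^*$, the projections $P$ of the frames in the support of $z_{w,x}$ preserve $\La_x$ away from $\p$.
For any such $P$, the lattice $P\La_x$ is an orthogonal summand of $\La_x$ away from $\p$, so $(PW,Px)$ is a pair.
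Call such a frame \emph{near} if $t=\tr(PP_1)$ is integral at $\p$, and \emph{far} otherwise.

In the basis $v_1,v_2$, the projection $P$ has diagonal entries $t,1-t$.
Its other entries are $\gamma$ and $\nu\ol\gamma$, where $\nu$ is independent of $P$ and $\nu\gamma\ol\gamma=t(1-t)$.
For near frames $|\nu||\gamma|^2\le1$, because $E_\p$ is a field.
So $\tr(PP')\in\CO_F$ for any two near frames.
By Proposition \ref{plane}\,(a), if $z_{w,x}$ vanishes on the far frames, then it vanishes identically.
By duality, $[\fa(\ell_1,x_1),\fa(\ell_2,x_2)]$ lies in the sum of the brackets belonging to far frames.

Let $P$ project onto either line of a far frame, so that $|t|=|1-t|>1$.
Write $Px_\p=v'y'$, $Pv_1=\alpha v'$ and $Pv_2=\beta v'$.
Then
$$
y'=\alpha y_1+\beta y_2,\qquad|\alpha|^2=|t|\,r_1/r',\qquad|\beta|^2=|t|\,r_2/r'.
$$
If $r_1>r_2$, then $|\alpha|>|\beta|$.
As $y'$ is primitive, $|\alpha|=1$ and so $r'>r_1$.
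If $r_1=r_2\ge r'$, then $|\beta|>1$ and $|y'\wedge y_1|=|\beta|\,|y_2\wedge y_1|>|y_2\wedge y_1|$.
\qed

We show that $[a_1,a_2]$ is central in $\h$ whenever $a_1,a_2$ lie in the spaces of pairs.
We use descending induction on $r=\max(r_1,r_2)$.
By Lemma \ref{level}\,(b) we may assume that the directions are distinct.
If $r_1\ne r_2$, the assertion follows from Lemma \ref{move} and the induction hypothesis.

For $r_1=r_2=r$ we use a second descending induction on $\varepsilon=|y_1\wedge y_2|$.
Let $a_3$ belong to a pair of size $r_3$ and direction $y_3$.
If $r_3\ne r$ or $|y_3\wedge y_1|>\varepsilon$, then $[a_1,a_3]$ and $[a_2,a_3]$ are already known to be central.
So $[[a_1,a_2],a_3]=0$ by the Jacobi identity.

Otherwise, rewrite $[a_1,a_2]$ by Lemma \ref{move}.
A term $[a_1',a_2']$ with a factor of size greater than $r$ is central.
In any other term, each factor either has size less than $r$, or has size $r$ and distance greater than $\varepsilon$ from $y_1$, hence from $y_3$.
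So $[a_1',a_3]$ and $[a_2',a_3]$ are central, and the term commutes with $a_3$.

This completes both inductions.
Hence $\h_3=0$, and Theorem \ref{B} is proven.
\qed

\subsection{Forms of high order}
Finally we prove Theorem \ref{C}.
We may assume $q\ge3$, and we put $g=q$ and $n_1=3q$.
Let $W=E^q$ with orthonormal basis $v_1,\dots,v_q$, and let $\CF_0=(Ev_1,\dots,Ev_q)$.
Put $b_i=v_1+\dots+v_i$.
For a permutation $\pi$, let $\CF_\pi$ be the Gram--Schmidt frame of $b_{\pi(1)},\dots,b_{\pi(q)}$.
Define the apartment cycle $z$ by $z(\CF_\pi)=\operatorname{sgn}\pi$, and by $z=0$ on all other frames.
A coordinate subspace containing $b_i$ contains $v_1,\dots,v_i$.
So $z(\CF_0)=1$, and $z$ vanishes on all other orderings of $\CF_0$.

Let $x=(v_1,\dots,v_q)\in W_\fin^g$.
As $W$ is definite, the orbit of $x$ under $\U(W)(F)$ is free and meets each compact set in a finite set.
Hence there is a locally constant, compactly supported $\ph:W_\fin^g\to T(W)$ with $\ph(x)\ne0$ which vanishes on the rest of the orbit.
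For a frame $\CF=(\ell_1,\dots,\ell_q)$, regard $\ph$ as an element of $\CS(\ell_1)\otimes\dots\otimes\CS(\ell_q)$, and put
$$
w=\sum_\CF z(\CF)\,(\theta_{\ell_1}\otimes\dots\otimes\theta_{\ell_q})(\ph)\ \in\ H^{\otimes q}.
$$
After taking the wedge product in the slots $i,i+1$, the theta tensor depends only on the panel of $\CF$.
Since $z$ is a cycle, all adjacent wedge products of $w$ vanish.
By Proposition \ref{coef},
$$
z_{w,x}(\CF)=\sum_{\ga\in\U(W)(F)}z(\ga^{-1}\CF)\,(\ga\ph)(x)=z(\CF)\,\ph(x).
$$

Let $\Ga$ be a torsion-free congruence subgroup with $w\in H^1(\Ga)^{\otimes q}$, so that $w\in R_q(\Ga)$.
There are $a_i\in\fa(Ev_i,x_i)$ with $w(a_1,\dots,a_q)\ne0$, and $w$ vanishes on all other orderings of the $a_i$.
So $w$, as a linear form on $U(\h)$, does not vanish on $[a_1,[a_2,\dots,a_q]]$.
Thus $\h_q\ne0$.
Since $\Ga\bs\B$ is a compact K\"ahler manifold, $\cl(\Ga)\ge q$.

It remains to choose the level independently of $n$.
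Fix $\ph$ for $n=n_1$.
For larger $n$, tensor it with one copy of a fixed non-zero vector of the finite Heisenberg representation of $W\otimes E$ for each new coordinate.
This does not change its support in $W_\fin^g$.
The factors of $w$ are then theta series of vectors $\alpha\otimes\beta_1\otimes\dots\otimes\beta_{n-n_1}$, where $\alpha$ and the $\beta_j$ come from finite sets independent of $n$.

Outside a finite set of rational primes, also independent of $n$, these vectors are unramified and so are fixed by the integral points of $G$.
Let $p$ be one of the remaining primes.
A subgroup of $G$ which moves only two coordinates acts only on $\alpha$ and on at most two of the $\beta_j$.
There are finitely many such configurations.
So for some $k\ge2$, independent of $n$, the congruence subgroups modulo $p^k$ of all these subgroups fix all our vectors.

The integral Lie algebra of $G$ at $p$ is the sum of its $2\times2$ blocks.
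By successive approximation, the block subgroups therefore generate a dense subgroup of the full congruence subgroup modulo $p^k$.
Hence $w\in H^1(\Ga_n(N))^{\otimes q}$ for some $N\ge3$ independent of $n$.
The theorem follows.
\qed

{\bf Question.}
Is there an $n_0$ such that $\cl(\Ga)$ is finite for every congruence subgroup $\Ga\subset G(F)$ whenever $n\ge n_0$?

\end{document}
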